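\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\IC}{\mathbb C}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\IA}{\mathbb A}
\newcommand{\CW}{\mathcal W}
\newcommand{\CM}{\mathcal M}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CT}{\mathcal T}
\newcommand{\CV}{\mathcal V}
\newcommand{\sM}{\mathsf M}
\newcommand{\sV}{\mathsf V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\br}{\mathbf r}
\newcommand{\bT}{\mathbf T}
\newcommand{\bl}{\boldsymbol\lambda}
\newcommand{\bnu}{{\boldsymbol\nu}}
\newcommand{\tl}{\widetilde\lambda}
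\newcommand{\eu}{\operatorname{eu}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Wh}{\operatorname{Wh}}

\begin{document}
\title{Affine Laumon spaces and $\CW$-algebra conformal blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The AGT correspondence with matter is proved in the presence of an arbitrary surface defect. For every ordered partition $\br$ of $N$, the instanton partition functions of the superconformal circular and linear $U(N)$ quivers, defined by integration over affine Laumon spaces of type $\br$, are shown to be torus and sphere conformal blocks of $\CW^k(\fsl_N,f)$, where $f$ has Jordan type $\br$. The identity involves an explicit abelian factor and an explicit change of coupling constants.
\end{abstract}

\tableofcontents

\section{Introduction}

Surface defects in four dimensional $U(N)$ gauge theory are labelled by ordered partitions $\br=(r_0,\ldots,r_{\ell-1})$ of $N$, and instantons in the presence of a defect are parameterized by affine Laumon spaces. The AGT correspondence \cite{AGT,W1} is expected to extend to this setting, with the principal $\CW$-algebra replaced by the algebra $\CW^k(\fsl_N,f)$ of a nilpotent element of Jordan type $\br$ \cite{BFFR,W2,KT}. In its original form the correspondence concerns theories with matter: partition functions of superconformal quivers should be conformal blocks.

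The two extreme cases are well studied. For $\br=(N)$, the pure theory was treated by Schiffmann and Vasserot \cite{SV} and by Maulik and Okounkov \cite{MO}, and matter was included in \cite{AFLT,FL2,Ne1,Ne2}. For $\br=(1,\ldots,1)$ the vertex algebra is affine, and the correspondence with matter was proposed in \cite{AT,KPPW}. In that case Negu\c t \cite{Ne3} solved the theory with adjoint matter and found the commutation relations of the bifundamental operator. Nekrasov and Tsymbaliuk \cite{NT} derived the Knizhnik--Zamolodchikov equation for the theory with $2N$ flavours.

For general $\br$, Wyllard \cite{W2} and Kanno and Tachikawa \cite{KT} formulated and tested the correspondence for non-conformal theories, and a $K$-theoretic approach was begun in \cite{Ne4}. Creutzig, Diaconescu and Ma \cite{CDM} matched the Poincar\'e series of the affine Laumon spaces with a $\CW$-algebra Verma character times the character of a commutative vertex algebra. That extra factor is nontrivial unless $\br$ is rectangular, so the cohomology is in general larger than the module on which conformal blocks are computed.

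This paper proves the correspondence with matter for every $\br$, and for all superconformal circular and linear quivers whose gauge groups are all $U(N)$. It turns out that the extra factor of \cite{CDM} splits off, whatever the masses.

To state the result, assume $N\geq2$, $\ell\geq1$ and $r_c\geq1$. Let $c:\IZ\to\IZ$ be the nondecreasing function which takes each value $c\in\{0,\ldots,\ell-1\}$ exactly $r_c$ times on $\{1,\ldots,N\}$ and satisfies $c(p+N)=c(p)+\ell$. Its fibers will be called blocks. The parameters of the circular quiver with $n\geq1$ nodes form a \emph{chain}. This is a sequence $\bl=(\lambda^i)_{i\in\IZ}$ in $\IC^N$ such that $\lambda^{i+n}-\lambda^i$ is a fixed multiple of $(1,\ldots,1)$. Set
\[
b^i=\lambda^i-\lambda^{i-1},\qquad m^i=\frac1N\sum_{p=1}^N b^i_p .
\]
The $m^i$ are the bifundamental masses. The coupling constants are $q_{i,c}$, with $i\in\IZ/n$ and $c\in\IZ/\ell$. Write
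\[
z_i=\prod_c q_{i,c},\qquad z_{ij}=z_iz_{i+1}\cdots z_{j-1},\qquad Q_c=\prod_i q_{i,c}.
\]
A product over $i<j$ always runs over $1\leq i\leq n$ and all integers $j>i$, and the subscript of $r_c$ is read modulo $\ell$.

The partition function $Z_\br(\bl;q)$ is defined in \eqref{eq:Z}. It also depends on an equivariant parameter $\kappa$. On the algebraic side, let $\sM_\lambda$ be the $\CW^{\kappa-N}(\fsl_N,f)$-module obtained from a generic affine Verma module by Hamiltonian reduction. The torus conformal block is
\begin{equation}\label{eq:F}
\CF_\br(\bl;x)=\Tr_{\sM_{\lambda^0}}\big(x_n^{\deg}\,\sV_n\cdots x_1^{\deg}\,\sV_1\big).
\end{equation}
Here $\sV_i$ is the vertex operator from $\sM_{\lambda^{i-1}}$ to $\sM_{\lambda^i}$ of the field of weight $Nm^i\omega_1$, normalized to have leading matrix element $1$. It is constructed in Section \ref{sec:red} when all $b^i_p$ are nonnegative integers. These values are Zariski dense, and the coefficients of \eqref{eq:F} will be shown to extend uniquely to rational functions. This extension is what is meant by the semi-degenerate block with arbitrary weights.

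The change of couplings is given by the following series. For $b^1,\ldots,b^n\in\IC$ let
\begin{equation}\label{eq:G}
G_c(b^1,\ldots,b^n)=\sum_{\mu^1,\ldots,\mu^n}\ \prod_{i=1}^n\prod_{s\geq1}
q_{i,c+s-1}^{\mu^i_s}\binom{b^i+\mu^{i-1}_s-\mu^i_{s+1}}{\mu^i_s-\mu^i_{s+1}},
\end{equation}
where the $\mu^i$ are partitions and $\mu^0=\mu^n$. With $\varepsilon_i$ denoting a standard basis vector, put
\begin{equation}\label{eq:mirror}
\eta_{i,c}=\frac{G_c(\varepsilon_i)}{G_c(0)},\qquad
x_{i,c}=q_{i,c}\,\frac{\eta_{i,c+1}\,\eta_{i+1,c}}{\eta_{i,c}\,\eta_{i+1,c+1}} .
\end{equation}
These series have integer coefficients and depend only on $n$ and $\ell$. One has $x=q$ if $n=1$ or $\ell=1$.

\begin{theo}\label{thm:main}
For every $\br$ and every $n\geq1$,
\begin{equation}\label{eq:main}
Z_\br(\bl;q)=K_\br\ \prod_{i<j}(1-z_{ij})^{Nm^i(m^j+1)/\kappa}\ \prod_{i=1}^n\prod_{p=1}^N\eta_{i,c(p)}^{\,b^i_p}\ \ \CF_\br(\bl;x),
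\end{equation}
where $x$ is given by \eqref{eq:mirror} and
\[
K_\br=\prod_{s\geq1}\Big[\big(1-(Q_0\cdots Q_{\ell-1})^s\big)^{-1}\prod_{c=0}^{\ell-1}(1-Q_c\cdots Q_{c+s-1})^{-\max(r_c-r_{c+s},0)}\Big].
\]
\end{theo}

For monotone $\br$, the series $K_\br$ is the character of a Heisenberg field times the unrefined commutative factor of \cite{CDM}. The case $n=1$ is the theory with adjoint matter. Linear quivers and sphere blocks follow by specialization, see Corollary \ref{cor:linear}. The theorem is an identity of partition functions: no action of the $\CW$-algebra on cohomology is constructed or used.

The proof shows that both sides have the same poles, the same residues and the same limit at infinity. This strategy goes back to Zamolodchikov \cite{Za}. It was applied to the Virasoro AGT relation by Poghossian \cite{Po} and by Fateev and Litvinov \cite{FL1}. The simultaneous limit of all internal weights is taken from Cho, Collier and Yin \cite{CCY}, and residues of rank $N$ partition functions without a defect were computed by Sysoeva and Bykov \cite{SB}.

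Section \ref{sec:laumon} fixes the geometric conventions. Section \ref{sec:Z} obtains the residues of $Z_\br$ from fixed loci of subtori. It also reduces the limit to a rank one function, which is evaluated in Appendix \ref{app}. Section \ref{sec:W} treats affine blocks and then passes to arbitrary $f$. The main step there is formula \eqref{eq:transform}, which expresses $\CW$-algebra blocks through affine ones without using generators or relations of the $\CW$-algebra. Section \ref{sec:comp} compares the two sides.

\section{Affine Laumon spaces}\label{sec:laumon}

This section recalls the orbifold description from \cite{FR,KT}. The conventions are those of \cite[Section 2]{CDM}, with the order of the colors reversed.

\subsection{The orbifold construction}

Framed rank $N$ torsion free sheaves $\CG$ on $\mathbb P^2$ correspond to stable ADHM data $(A_1,A_2,I,J)$ on a pair of spaces $(V,W)$, with $W=\IC^N$ \cite{Na}. The moduli space is smooth and is projective over the affine quotient. A point of the affine quotient records $\CG^{\vee\vee}$ and the cycle of $\CG^{\vee\vee}/\CG$. Its coordinate ring is generated by the traces of words in $A_1,A_2$ and by the entries of $J\cdot(\text{word})\cdot I$.

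Let $\bT$ be the usual torus, with basic characters $T_1,T_2,Z_1,\ldots,Z_N$, and put $Z_{p+N}=Z_p$. Give $T_1,T_2,Z_p$ the colors $0,-1,c(p)\in\IZ/\ell$. This defines a subgroup $\boldsymbol\mu_\ell\subset\bT$. Its fixed components are the affine Laumon spaces $\CM(\br,\mathbf n)$, where $n_c$ is the dimension of the color $c$ part of $V$.

Every $\lambda\in\IC^N$ is extended to a sequence by $\lambda_{p+N}=\lambda_p-\kappa$. The equivariant parameters of $T_1,T_2,Z_p$ are taken to be $1$, $-\kappa/\ell$ and $\lambda_p+c(p)\kappa/\ell$. Then, for all integers $p,p',d$,
\begin{equation}\label{eq:weight}
Z_p^{-1}Z_{p'}T_1^dT_2^{c(p')-c(p)}\quad\text{has color zero and weight}\quad\lambda_{p'}-\lambda_p+d .
\end{equation}

\subsection{Fixed points and bifundamental matter}

The fixed points of $\bT$ are the $N$-tuples of partitions $\mu=(\mu_1,\ldots,\mu_N)$. At such a point
\[
W=\sum_pZ_p,\qquad V=\sum_p\sum_{s\geq1}\sum_{l=1}^{\mu_{p,s}}Z_pT_1^{1-l}T_2^{1-s}.
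\]
The spaces $\mathrm{Ext}^1(\CG,\CG'(-\infty))$ form a vector bundle on the product of two moduli spaces \cite{CO}. Let $\CE$ be its color zero part on a product of two affine Laumon spaces. Put $P=(1-T_1^{-1})(1-T_2^{-1})$ and $S=W-PV$, and let $[\ \ ]_0$ denote the color zero part. In $K$-theory,
\begin{equation}\label{eq:E}
\CE=\big[W^*V'+T_1T_2V^*W'-(1-T_1)(1-T_2)V^*V'\big]_0=\Big[\frac{W^*W'-S^*S'}{P}\Big]_0 .
\end{equation}
On the diagonal, with equal parameters, this is the tangent bundle.

\section{The partition function}\label{sec:Z}

Attach to node $i$ an affine Laumon space with parameters $\lambda^i$, and integrate the product of the Euler classes of $\CE$ over all the nodes. By localization the generating function is
\begin{equation}\label{eq:Z}
Z_\br(\bl;q)=\sum_{\mu^1,\ldots,\mu^n}\ \prod_{i=1}^n\frac{\eu\CE(\mu^{i-1},\mu^i)}{\eu\CE(\mu^i,\mu^i)}\prod_cq_{i,c}^{n_c(\mu^i)} .
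\end{equation}
Here $\mu^0=\mu^n$ is taken with the parameters $\lambda^0$. The coefficients will be regarded as rational functions of $\lambda^0$, with $\kappa$ and the differences $b^i$ fixed and generic.

\subsection{Poles and residues}

A \emph{resonance of type $\br$} is a triple of integers $(p,p',d)$ with
\[
p\not\equiv p'\pmod N,\qquad c(p)<c(p'),\qquad d\geq1,
\]
taken up to translation of $(p,p')$ by $N$. Put $w(\lambda)=\lambda_{p'}-\lambda_p+d$ and $(y)_d=y(y-1)\cdots(y-d+1)$. If $w(\lambda)=0$, set $\tl=\lambda-d(\varepsilon_p-\varepsilon_{p'})$, with subscripts modulo $N$, and
\begin{gather*}
\Pi^-(y)=\prod_{c(p)\leq c(j)<c(p')}(\lambda_p-y_j)_d,\qquad
\Pi^+(y)=\prod_{c(p)<c(j)\leq c(p')}(y_j-\lambda_{p'})_d,\\
\Pi^0=\Pi^-(\tl)\ \frac{\Pi^+(y)}{y_{p'}-\lambda_{p'}}\Big|_{y=\lambda}.
\end{gather*}
The products are over $j\in\IZ$. No factor of $\Pi^0$ vanishes at a generic point of $w=0$.

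Given a chain with $w(\lambda^i)=0$, use these definitions with $\lambda=\lambda^i$. Let $\widetilde{\bl}=(\tl^j)$ be the chain obtained by subtracting $d(\varepsilon_p-\varepsilon_{p'})$ from the terms with $j\equiv i$ modulo $n$. A power series $Y(\bl;q)$ with rational coefficients \emph{satisfies the recursion of type $\br$} if its poles in $\lambda^0$ are simple, lie on the hyperplanes $w(\lambda^i)=0$ of the resonances, and obey
\begin{equation}\label{eq:rec}
w(\lambda^i)\,Y(\bl)\Big|_{w(\lambda^i)=0}=\frac{\Pi^-(\lambda^{i-1})\,\Pi^+(\tl^{i+1})}{\Pi^0}\,\big(q_{i,c(p)}\cdots q_{i,c(p')-1}\big)^d\ Y(\widetilde{\bl}).
\end{equation}
Note that $\tl^{i+1}=\lambda^{i+1}$ unless $n=1$.

\begin{prop}\label{prop:Zrec}
$Z_\br$ satisfies the recursion of type $\br$.
\end{prop}

\begin{proof}
By \eqref{eq:weight}, a pole in $\lambda^0$ lies on a hyperplane $w(\lambda^i)=0$ for some integers $p,p',d$ with $p\not\equiv p'$. Localize all the other nodes to fixed points. What remains are integrals $\int_X\phi$, where $X=\CM(\br,\mathbf n)$ has parameters $\lambda=\lambda^i$ and $\phi$ is a product of Euler classes. Let $\bT'$ be the kernel of the character \eqref{eq:weight}, and let $X'=X^{\bT'}$. Then
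\[
\int_X\phi=\int_{X'}\frac{\phi}{\eu N_{X'}},
\]
and the integrand is regular at a generic point of the hyperplane. In particular there is no pole if $X'$ is compact.

A generator of the coordinate ring of the affine quotient vanishes on $X'$ unless its character is trivial on $\bT'$. Hence all traces vanish. For a word with $d'-1$ letters $A_1$ and $s'-1$ letters $A_2$, the entry $J_{j'}(\text{word})I_j$ takes values in the character $Z_j^{-1}Z_{j'}T_1^{d'}T_2^{s'}$, where $d',s'\geq1$. So $X'$ is compact unless the hyperplane comes from a resonance.

Suppose that $(p,p',d)$ is a resonance and put $s=c(p')-c(p)$. By the ADHM equation, reordering a word changes $J(\text{word})I$ by products of entries of shorter words. For the words that survive, these products vanish on $X'$. Therefore
\[
\pi=J_{p'}A_1^{d-1}A_2^{s-1}I_p:\ X'\longrightarrow\IA^1
\]
is proper, and $\bT$ acts on the target with weight $w$. Pushing forward along $\pi$ shows that the pole is simple and that
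\begin{equation}\label{eq:fiber}
w\int_X\phi\ \Big|_{w=0}=\int_{\pi^{-1}(1)}\frac{\phi}{\eu N_{X'}}
\end{equation}
in $\bT'$-equivariant cohomology. The fiber is smooth because $\bT$ is transitive on $\IA^1\setminus0$.

To identify the fiber, take $V=\IC[A_1,A_2]/(A_1^d,A_2^s)$. Let $I_p$ be its unit, let $J_{p'}$ be the coefficient of $A_1^{d-1}A_2^{s-1}$, and let the other components of $I,J$ vanish. This ADHM datum is stable and costable, so it defines a $\bT'$-equivariant vector bundle $\CG_1$. The character of $V$ is
\[
R=Z_p\,(1-T_1^{-d})(1-T_2^{-s})/P .
\]
On $\bT'$ one has $Z_{p'}=Z_pT_1^{-d}T_2^{-s}$. Hence the fiber of $\CG_1$ at the origin has character
\[
\widetilde W=W-PR=W-Z_p-Z_{p'}+Z_pT_1^{-d}+Z_{p'}T_1^d ,
\]
which is the framing with parameters $\tl$.

The invariants determine the double dual. Thus $\pi^{-1}(1)$ consists of the invariant subsheaves of $\CG_1$ with quotient supported at the origin and of the appropriate colored length. Since $\CG_1|_{\IA^2}\cong\widetilde W\otimes\mathcal O$ equivariantly, they correspond to such subsheaves of the trivial bundle with fiber $\widetilde W$. These form the whole fixed locus $\widetilde X'$ of $\bT'$ in an affine Laumon space $\widetilde X$ with parameters $\tl$, because $\tl$ lies on no resonance. In particular $\widetilde X'$ is compact. The dimension vector of $\widetilde X$ is $\mathbf n$ minus that of $R$, which gives the monomial in \eqref{eq:rec}.

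Under this identification $V=R+\widetilde V$, so the class $S$ is unchanged. By \eqref{eq:E}, the two adjacent bundles $\CE$ together exceed their counterparts on $\widetilde X$ by the constant character
\[
\big[(W^{i-1})^*R+T_1T_2R^*\widetilde W^{i+1}\big]_0 .
\]
For $n=1$ the same holds for the single bundle $\CE$. The Euler class of this character is $\Pi^-(\lambda^{i-1})\Pi^+(\tl^{i+1})$. Likewise $TX-T\widetilde X=[\widetilde W^*R+T_1T_2R^*W]_0$. This contains one trivial weight, tangent to $\IA^1$, and the product of its other weights is $\Pi^0$. Substitution in \eqref{eq:fiber} gives \eqref{eq:rec}.
\end{proof}

\subsection{The limit at infinity}

For a series $Y(\bl)$, let $Y_\infty$ denote the coefficientwise limit under $\lambda^i\mapsto\lambda^i+\tau a$ for all $i$, as $\tau\to\infty$. Here $a\in\IC^N$ is any vector with $\mathbb Q$-linearly independent entries. Put
\[
(b,b')=\sum_pb_pb'_p-\frac1N\sum_pb_p\sum_pb'_p,\qquad H=\prod_{i<j}(1-z_{ij})^{(b^i,b^j)/\kappa}.
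\]

\begin{lemm}\label{lem:unique}
Two series which satisfy the recursion of type $\br$ and have the same limit are equal.
\end{lemm}

\begin{proof}
Suppose they agree, as rational functions, in all degrees below a given one. By \eqref{eq:rec} their difference in that degree has no poles in $\lambda^0$. It is then a polynomial in $\lambda^0$ which tends to zero in a Zariski dense set of directions, so it vanishes.
\end{proof}

\begin{prop}\label{prop:Zlim}
One has
\[
(Z_\br)_\infty=H\prod_{i<j}(1-z_{ij})^{Nm^i(m^j+1)/\kappa}\ \prod_{i,p}\eta_{i,c(p)}^{\,b^i_p}\ \prod_c\prod_{s\geq1}(1-Q_c\cdots Q_{c+s-1})^{-r_c}.
\]
\end{prop}

\begin{proof}
Split \eqref{eq:E} into terms $\CE_{pp'}$ according to the framing indices. For $p\neq p'$ every weight of $\CE_{pp'}$ is asymptotic to $\tau(a_{p'}-a_p)$. The term of \eqref{eq:E} divisible by $1-T_1$ has rank zero. So the rank of $\CE_{pp'}(\mu,\mu')$ is a function of $\mu$ plus a function of $\mu'$. The total rank is therefore the same in the numerator and the denominator of \eqref{eq:Z}, and the ratio of these factors tends to $1$.

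The terms with $p=p'$ give a product of $N$ rank one partition functions, with colors $c(p)$ and masses $b_p^1,\ldots,b_p^n$. Now apply Proposition \ref{prop:rankone} and the identity $\sum_pb^i_p(b^j_p+1)=(b^i,b^j)+Nm^i(m^j+1)$.
\end{proof}

\section{$\CW$-algebras}\label{sec:W}

This section establishes the recursion and computes the limit for conformal blocks, first for $f=0$ and then in general.

\subsection{Affine vertex operators}

Let $\alpha_p$, $p\in\IZ/N$, be the simple roots of $\widehat{\fsl}_N$, let $\Lambda$ be the root lattice, and let $\delta$ be the basic imaginary root. The finite part of $\theta\in\Lambda$ is written $\bar\theta\in\IZ^N$. A vector $\lambda$ defines a weight of level $\kappa$ by $(\lambda,\alpha_p)=\lambda_p-\lambda_{p+1}$.

Let $M_\lambda=\bigoplus_\theta M_\lambda[\theta]$ be the Verma module of highest weight $\lambda-\rho$, where $M_\lambda[\theta]$ has weight $\lambda-\rho-\theta$. Denote its highest weight vector by $v_\lambda$, and its Shapovalov form by $\Sh_\lambda$. The form is contravariant for the Chevalley anti-involution $X\mapsto X^{\mathsf t}$. By the Kac--Kazhdan formula \cite{KK}, its determinant on $M_\lambda[\theta]$ is, up to a nonzero constant and a power of $\kappa$,
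\begin{equation}\label{eq:KK}
\prod_{(p,p',d)}w(\lambda)^{\dim M_\lambda[\theta-d\beta]},\qquad\beta=\alpha_p+\cdots+\alpha_{p'-1}.
\end{equation}
The product runs over the resonances of type $(1,\ldots,1)$. When $w(\lambda)=0$ there is an embedding $\iota:M_{\tl}\to M_\lambda$ of degree $d\beta$. The products $\Pi^\pm,\Pi^0$ of type $(1,\ldots,1)$ will carry a subscript $B$.

For $b\in\IC^N$, let $U_b$ have the basis $u_{b'}$, where $b'-b\in\IZ^N$ has sum zero. The matrix units act by
\[
E_{jj'}u_{b'}=(b'_j+1-\delta_{jj'})\,u_{b'+\varepsilon_j-\varepsilon_{j'}} .
\]
This is the action of $\xi_j\partial/\partial\xi_{j'}$ on the divided powers $\prod_p\xi_p^{b'_p}/\Gamma(b'_p+1)$. The loop algebra acts by evaluation at $t=1$.

Let $b=\lambda'-\lambda$. By Frobenius reciprocity there are unique bilinear forms $\Phi^{\lambda'}_\lambda(u)$ on $M_{\lambda'}\times M_\lambda$, linear in $u\in U_b$, such that
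\begin{equation}\label{eq:Phi}
\Phi(u)(X^{\mathsf t}v',v)-\Phi(u)(v',Xv)=\Phi(Xu)(v',v),\qquad\Phi(u_{b'})(v_{\lambda'},v_\lambda)=\delta_{bb'} .
\end{equation}
Every solution of the first relation is a multiple of this one. In PBW bases the forms are polynomial in $\lambda,\lambda',\kappa$.

If $b\in\IZ_{\geq0}^N$, the $u_{b'}$ with a negative index span a submodule, and $\Phi$ factors through the quotient $S^{|b|}\IC^N$, where $|b|=\sum b_p$. In particular $\Phi^\lambda_\lambda(u_0)=\Sh_\lambda$. For generic $\lambda'$, the vertex operator at the point $1$ is
\[
\CV^{\lambda'}_\lambda(u)=\Sh_{\lambda'}^{-1}\Phi^{\lambda'}_\lambda(u):\ M_\lambda\longrightarrow\prod_\theta M_{\lambda'}[\theta].
\]

The next lemma evaluates singular vectors, in the spirit of \cite{MFF}.

\begin{lemm}\label{lem:sing}
At a generic point of the hyperplane of a resonance of type $(1,\ldots,1)$ there are constants $C^\pm\neq0$ such that, for all $y\in\IC^N$,
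\begin{align*}
\Phi^y_\lambda(u)(v',\iota v)&=C^+\,\Pi^+_B(y)\,\Phi^y_{\tl}(u)(v',v),\\
\Phi^\lambda_y(u)(\iota v',v)&=C^-\,\Pi^-_B(y)\,\Phi^{\tl}_y(u)(v',v).
\end{align*}
\end{lemm}

\begin{proof}
The left hand sides satisfy the first relation in \eqref{eq:Phi}, so only the scalar factors have to be found. If $p'=p+1$, the singular vector is the $d$-th power of a Chevalley generator applied to $v_\lambda$. The factors are then $(-1)^d(y_{p+1}-\lambda_{p+1})_d$ and $(\lambda_p-y_p)_d$, at every point of the hyperplane.

In general, let the affine Weyl group act by periodic permutations of $\IZ$, with $(\sigma\lambda)_{\sigma(j)}=\lambda_j$. Suppose all $\lambda^\circ_j-\lambda^\circ_{j+1}$ are positive integers. Then $\mathrm{Hom}(M_{\sigma\lambda^\circ},M_{\lambda^\circ})$ is one dimensional \cite[Section 9.2]{Ku}. Along a reduced word for $\sigma$, its generator is a composition of embeddings of the kind just considered. Set
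\[
P^+_\sigma(y)=\prod_{j=1}^N\ \prod_{l=j+1}^{\sigma(j)}\Gamma(1+y_l-\lambda^\circ_j)^{-1},\qquad
P^-_\sigma(y)=\prod_{j=1}^N\ \prod_{l=j}^{\sigma(j)-1}\Gamma(1+\lambda^\circ_j-y_l).
\]
Here and below, $\prod_{l=j+1}^{j'}$ means $(\prod_{l=j'+1}^{j})^{-1}$ if $j'<j$.

Let $s$ be the reflection exchanging $p$ and $p'$. If $\lambda=\sigma\lambda^\circ$ satisfies $w(\lambda)=0$, then $P^\pm_{s\sigma}/P^\pm_\sigma=\Pi^\pm_B$. Applied to simple reflections, this shows by induction on length that the factors for $M_{\sigma\lambda^\circ}\subset M_{\lambda^\circ}$ are nonzero constant multiples of $P^\pm_\sigma$. Applied to $s$, it then shows that the factors for any embedding $M_{\tl}\subset M_\lambda$ are nonzero constant multiples of $\Pi_B^\pm$.

If $\sigma$ takes a simple root to $\beta$, these points $(\lambda,\kappa)$ are Zariski dense in the hyperplane. The singular vector can be chosen polynomial on the hyperplane, so the lemma follows.
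\end{proof}

\begin{lemm}\label{lem:shap}
Along the same hyperplane $\Sh^{-1}$ has a simple pole, and
\[
w(\lambda)\Sh_\lambda^{-1}\big|_{w=0}=(C^+C^-\Pi^0_B)^{-1}\ \iota\,\Sh_{\tl}^{-1}\,\iota^* .
\]
\end{lemm}

\begin{proof}
By \eqref{eq:KK}, at a generic point the kernel of $\Sh_\lambda$ is $\iota M_{\tl}$, and $M_{\tl}$ is simple. The derivative of $\Sh$ in the direction $\varepsilon_{p'}$ restricts to a contravariant form on the kernel. Since $w$ has derivative $1$ in this direction, it suffices to show that this form is $C^+C^-\Pi^0_B\Sh_{\tl}$.

Write $\iota v_{\tl}=\Sigma v_\lambda$ and keep $\Sigma\in U(\widehat\fn_-)$ fixed. Consider the polynomial
\[
F(y',y)=\Phi^{y'}_y(u_{y'-y})(\Sigma v_{y'},\Sigma v_y).
\]
The required scalar is the derivative of $F(y,y)$ at $y=\lambda$. By Lemma \ref{lem:sing}, $F(\lambda,y)$ is divisible by $\lambda_p-y_p$, so its derivative in the direction $\varepsilon_{p'}$ vanishes at $\lambda$. By the same lemma, $F(y',\lambda)$ is $C^+\Pi_B^+(y')$ times a polynomial whose value at $y'=\lambda$ is $C^-\Pi^-_B(\tl)$. Its derivative is therefore $C^+C^-\Pi_B^0$.
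\end{proof}

\subsection{Affine conformal blocks}

Put $\CV_i=\CV^{\lambda^i}_{\lambda^{i-1}}(\sum_{b'}u_{b'})$. Only one $b'$ contributes to the map between two given weight spaces. Let $x_i^{\deg}$ act on $M_{\lambda^i}[\theta]$ by a formal monomial $x_i^\theta$, and set
\[
\CT(\bl)=\Tr_{M_{\lambda^0}}\big(x_n^{\deg}\CV_n\cdots x_1^{\deg}\CV_1\big).
\]
In this section $z_i=x_i^\delta$ and $Q^\beta=\prod_ix_i^\beta$. Sums and products over positive roots include multiplicities, and $D=\prod_{\beta>0}(1-Q^\beta)$.

\begin{prop}\label{prop:T}
$\CT$ satisfies the recursion of type $(1,\ldots,1)$, and $\CT_\infty=H/D$.
\end{prop}

\begin{proof}
The poles come from the factors $\Sh_{\lambda^i}^{-1}$. Insert Lemma \ref{lem:shap}, and absorb first $\iota^*$ and then $\iota$ by Lemma \ref{lem:sing}. The result is \eqref{eq:rec}.

The limit follows from the Knizhnik--Zamolodchikov--Bernard equations \cite{Be,EK}, which take the following form. Let $E_\beta,F_\beta$ be dual bases of the positive and negative root spaces. The Casimir operator shows that $\sum F_\beta E_\beta$ acts on $M_{\lambda^i}[\theta_i]$ by
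\[
\Delta_i=(\lambda^i,\theta_i)-\tfrac12(\theta_i,\theta_i).
\]
Regard $\theta_i$ as the operator which reads off the exponent of $x_i$. Insert $\sum F_\beta E_\beta$ at node $i$, move $E_\beta$ around the trace to the right, and then move $F_\beta$ to the left. This gives
\[
\Big(\Delta_i-\sum_{\beta>0}\frac{Q^\beta}{1-Q^\beta}(\lambda^i-\rho-\theta_i,\beta)\Big)\CT
=-\sum_{\beta>0}\ \sum_{j\leq i<j'}(x_j\cdots x_{j'-1})^\beta\,\Omega_\beta^{jj'}\CT .
\]
Here $j,j'\in\IZ$, and $\Omega^{jj'}_\beta\CT$ is the trace with $E_\beta$ applied to the $j$-th inserted vector and then $F_\beta$ to the $j'$-th.

A matrix unit acts on $\sum u_{b'}$ by multiplying each term by a linear function of $b'$. So $\Omega_\beta^{jj'}$ is a polynomial in the operators $b^l-\bar\theta_l+\bar\theta_{l-1}$. It is independent of $\lambda^0$ and commutes with $D$.

The case where all $b^l=0$ shows that the operator on the left annihilates $1/D$. By the Leibniz rule it therefore equals $D^{-1}\Delta_iD$. Hence $Y=D\CT$ satisfies
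\[
\Delta_iY=-\sum_{\beta>0}\ \sum_{j\leq i<j'}(x_j\cdots x_{j'-1})^\beta\,\Omega_\beta^{jj'}Y .
\]
If $\bar\theta_i\neq0$, then $\Delta_i\to\infty$ in the limit. If $\theta_i=l\delta$, then $\Delta_i=l\kappa$. By induction on the degree, $Y_\infty$ exists and involves only the $z_i$. Real roots do not contribute to the limiting equation for these terms, which reads
\[
\kappa\,z_i\frac{\partial Y_\infty}{\partial z_i}=-\sum_{j\leq i<j'}\frac{z_{jj'}}{1-z_{jj'}}\,(b^j,b^{j'})\,Y_\infty .
\]
Its solution with constant term $1$ is $H$.
\end{proof}

\subsection{Quantum Hamiltonian reduction}\label{sec:red}

Let $\fl\subset\fsl_N$ be the block diagonal subalgebra, $\fn_L$ its strictly lower triangular part, and $\Lambda_L$ its root lattice. Let $D_L$ be the part of $D$ coming from the roots of $\fl$. Identify $\Lambda/\Lambda_L$ with $\IZ^\ell$ by setting $x_i^{\alpha_p}=x_{i,c(p)}$ if $p$ is the last element of its block, and $x_i^{\alpha_p}=1$ otherwise.

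Let $h(p)$ be the number of elements which follow $p$ in its block. Put
\[
f=\sum_{h(p)>0}E_{p,p+1},\qquad\fm=\mathrm{span}\{E_{jj'}:h(j)<h(j')\},\qquad\fa=\fm[t,t^{-1}].
\]
The grading $\deg E_{jj'}=h(j')-h(j)$ is the even good grading of an aligned pyramid for $f$ \cite{EKac}, and $\fm$ is its positive part. Let $\chi$ be the character $Xt^l\mapsto\delta_{l,0}\operatorname{tr}(fX)$ of $\fa$. Define
\[
\sM_\lambda=H^{\frac\infty2+\bullet}(\fa,M_\lambda\otimes\IC_\chi).
\]
This is the minus reduction of \cite{FKW,Ar}. Its complex differs from that of \cite{KRW} by spectral flow along the grading, so $\sM_\lambda$ is a module over $\CW^{\kappa-N}(\fsl_N,f)$. It is graded by $\Lambda/\Lambda_L$, that is, by conformal weight and by the center of $\fl$.

For $b\in\IZ^N_{\geq0}$ consider the vector
\[
u^\br=\frac1{|b|!}\Big(\sum_{h(p)=0}\xi_p\Big)^{|b|}\in S^{|b|}\IC^N .
\]
It is annihilated by $\fm$, which is the reason for choosing the aligned grading. So it is a cocycle in the reduction of the Weyl module of highest weight $|b|\omega_1$, and $\CV^{\lambda'}_\lambda(u^\br)$ commutes with the BRST differential. The induced map on cohomology is the $\CW$-algebra vertex operator of this cocycle.

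Lemma \ref{lem:top} shows that its leading matrix element is nonzero. Dividing by it gives the operators $\sV_i$ of \eqref{eq:F}. Conjugation by $x^{\deg}$ moves the insertion point and rescales the $\xi_p$ in $u^\br$. Thus the variables $x_{i,c}$ account for the positions and polarizations of the fields, as well as for the twist around the torus.

For an $\fl$-module $M$, let $\Wh(M)$ be the space of $\fn_L$-coinvariants of $M\otimes\IC_\chi$. The PBW theorem gives $\Wh(M_\lambda)$ a basis independent of $\lambda$. Its graded pieces are finite dimensional and its character is $D_L/D$. Call a chain \emph{integral} if all $b^i\in\IZ_{\geq0}^N$.

\begin{lemm}\label{lem:EP}
For generic $(\lambda,\kappa)$ the cohomology $\sM_\lambda$ lies in degree zero, and
\begin{equation}\label{eq:char}
\ch\sM=\prod_{s\geq1}\Big[\big(1-(Q_0\cdots Q_{\ell-1})^s\big)\prod_c(1-Q_c\cdots Q_{c+s-1})^{-\min(r_c,r_{c+s})}\Big].
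\end{equation}
For an integral chain with generic $(\lambda^0,\kappa)$, the ordered product $\mathcal O$ of the operators $x_i^{\deg}\CV^{\lambda^i}_{\lambda^{i-1}}(u^\br)$ satisfies
\[
\frac{\Tr_{\sM_{\lambda^0}}\mathcal O}{\ch\sM}=\frac{D}{D_L}\Tr_{\Wh(M_{\lambda^0})}\mathcal O .
\]
\end{lemm}

\begin{proof}
Let $\fa_\pm$ be the sums of the positive and the negative root spaces in $\fa$. The complex is
\[
M_\lambda\otimes\IC_\chi\otimes{\textstyle\bigwedge}\fa_-\otimes{\textstyle\bigwedge}\fa_+^* .
\]
In each $\IZ^\ell$-degree the number of ghosts is bounded, so all the filtrations below are finite.

The module $M_\lambda\otimes\IC_\chi$ is free over $U(\fa_-)$. It is cofree over $U(\fa_+)$, because $M_\lambda$ is isomorphic to its contragredient. The spectral sequence beginning with $\fa_-$-homology excludes negative degrees, and the one beginning with $\fa_+$-cohomology excludes positive degrees. This is the vanishing argument of \cite{Vo}.

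The degree zero part of $\fa$ is $\fn_L$. Let $\bigwedge'$ be the exterior algebra of the remaining ghosts, which has finite dimensional graded pieces. Filter the complex by the cohomological degree in $\bigwedge'$. The first page is the $\fn_L$-homology of $M_\lambda\otimes\IC_\chi\otimes\bigwedge'$. By freeness it equals $\Wh(M_\lambda\otimes\bigwedge')$, and it is finite dimensional in each degree. So traces on $\sM_\lambda$ are supertraces on this page.

Now filter $\bigwedge'$ by $\fn_L$-submodules with trivial quotients. Again by freeness, the associated graded space is $\Wh(M_\lambda)\otimes\bigwedge'$. The vertex operators act on the first factor only. Hence the supertrace is the trace on $\Wh(M_\lambda)$ times the supercharacter of $\bigwedge'$ in the variables $Q$. The same holds for characters, which proves the trace formula.

Finally, the ghosts cancel in $D_L/D$ exactly the roots $\alpha_j+\cdots+\alpha_{j'-1}$ with $h(j)\neq h(j')$. This leaves \eqref{eq:char}.
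\end{proof}

Define
\[
g(y,y')=\prod_{\substack{1\leq j<j'\leq N\\ c(j)=c(j')}}\Gamma(1+y'_{j'}-y_j),\qquad
\gamma(\lambda,\lambda')=\frac{g(\lambda',\lambda')}{g(\lambda,\lambda')} .
\]
If $b=\lambda'-\lambda\in\IZ_{\geq0}^N$, then $\gamma^{-1}$ is the polynomial $\prod_{j<j'}\prod_{l=1}^{b_j}(\lambda'_{j'}-\lambda'_j+l)$, with $j,j'$ as above. A \emph{Levi hyperplane} is one on which the difference of two coordinates in the same block is constant. The pole estimate in the next lemma is of the kind used by Etingof and Styrkas \cite{ES}.

\begin{lemm}\label{lem:top}
Fix $b\in\IZ_{\geq0}^N$. The matrix elements of $\gamma^{-1}\CV^{\lambda'}_\lambda(u)$ in PBW bases have no poles along Levi hyperplanes. The leading matrix element of $\CV^{\lambda'}_\lambda(u^\br)$ from $\Wh(M_\lambda)$ to $\Wh(M_{\lambda'})$, and hence from $\sM_\lambda$ to $\sM_{\lambda'}$, is $\gamma(\lambda,\lambda')$.
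\end{lemm}

\begin{proof}
By Lemmas \ref{lem:sing} and \ref{lem:shap}, the pole of $\CV$ at $\lambda'_{j'}-\lambda'_j+d=0$ is at most simple, and its residue contains the factor $(b_j)_d$. So the pole is absent for $d>b_j$, and it is cancelled by $\gamma^{-1}$ otherwise. This proves the first claim.

Let $\varphi(u)$ be the coefficient of $v_{\lambda'}$ in the image of $\CV(u)v_\lambda$ in $\Wh(M_{\lambda'})$. It involves only degrees in $\Lambda_L$, so all its poles are Levi hyperplanes. Therefore $\varphi(u^\br)/\gamma$ is a polynomial in $\lambda'$, and it suffices to show that it tends to $1$.

If $u$ has weight $b-\theta$, then $\varphi(u)=0$ unless $\theta$ is a sum of positive roots of $\fl$. The Casimir operator of $\fl$ gives
\[
\big((\lambda',\theta)-\tfrac12(\theta,\theta)\big)\varphi(u)=-\varphi(fu),\qquad\varphi(u_b)=1 .
\]
The leading term $\varphi_0$ of $\varphi$ at infinity is determined by the same recursion with $(\theta,\theta)$ dropped. That recursion says that $\varphi_0$ is an eigenfunctional of the matrix $\mathrm{diag}(\lambda')-f$, with eigenvalue $\sum_j\lambda'_jb_j$. Its solution is
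\[
\varphi_0=\prod_j\zeta_j^{b_j},\qquad
\zeta_j=\sum_{\substack{j'\geq j\\ c(j')=c(j)}}\ \prod_{l=j+1}^{j'}(\lambda'_l-\lambda'_j)^{-1}\ \frac{\partial}{\partial\xi_{j'}} .
\]
Thus $\varphi_0(u^\br)=\prod_{j<j'}(\lambda'_{j'}-\lambda'_j)^{-b_j}$, the product being over pairs in the same block. This is also the leading term of $\gamma$.
\end{proof}

\subsection{Conformal blocks of $\CW$-algebras}

Let $M^L_\lambda=\bigoplus_{\theta\in\Lambda_L}M_\lambda[\theta]$, a Verma module over $\fl$. Let $\CT^L$ be the part of $\CT$ with all degrees in $\Lambda_L$. For generic $\lambda$, restriction to $\fl$ gives
\[
M_\lambda=\bigoplus_{\nu\in\Lambda}M^L_{\lambda-\bar\nu}\otimes N_\nu,\qquad\sum_\nu\dim N_\nu\,Q^\nu=D_L/D .
\]
Each class modulo $\Lambda_L$ contains finitely many $\nu$ with $N_\nu\neq0$.

The weight spaces of $U_b$ are one dimensional. So the component of $\CV^{\lambda'}_\lambda(u)$ from the summand $\nu$ to the summand $\nu'$ is a tensor product. Its first factor is the part of $\CV^{\lambda'-\bar\nu'}_{\lambda-\bar\nu}(u)$ with degrees in $\Lambda_L$. Its second factor is a map $A_{\nu'\nu}:N_\nu\to N_{\nu'}$, independent of $u$. For $\bnu=(\nu_1,\ldots,\nu_n)$ let $B_\bnu$ be the trace of the product of these maps around the chain. Then
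\begin{equation}\label{eq:expand}
\CT(\bl)=\sum_\bnu B_\bnu(\bl)\,x^\bnu\,\CT^L(\bl-\bar\bnu).
\end{equation}
Since $\CT^L$ has constant term $1$, this identity determines the $B_\bnu$ recursively. They are rational functions of $(\bl,\kappa)$.

For an integral chain the same decomposition computes the trace on $\Wh(M_{\lambda^0})=\bigoplus N_\nu$. By Lemma \ref{lem:top}, the first tensor factor becomes the scalar $\gamma(\lambda-\bar\nu,\lambda'-\bar\nu')$. That lemma does not apply when $b-\bar\nu'+\bar\nu$ has a negative entry, but then $A_{\nu'\nu}=0$. Put $\gamma(\bl)=\prod_{i=1}^n\gamma(\lambda^{i-1},\lambda^i)$. Lemma \ref{lem:EP} now yields
\begin{equation}\label{eq:transform}
\frac{\CF_\br(\bl;x)}{\ch\sM}=\frac{D}{D_L}\sum_\bnu B_\bnu(\bl)\,\frac{\gamma(\bl-\bar\bnu)}{\gamma(\bl)}\,x^\bnu ,
\end{equation}
with all degrees reduced modulo $\Lambda_L$.

Each coefficient on the right is a finite sum of rational functions of $(\bl,\kappa)$, and integral chains are Zariski dense. So \eqref{eq:transform} is the unique rational extension of the conformal block announced in the introduction.

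\begin{prop}\label{prop:F}
$\CF_\br$ satisfies the recursion of type $\br$ in the variables $x$, and $(\CF_\br)_\infty=H\ch\sM$.
\end{prop}

\begin{proof}
\emph{Poles.} By \eqref{eq:KK}, \eqref{eq:expand} and \eqref{eq:transform}, the denominators are products of $\kappa$, of the forms $w(\lambda^i)$ for resonances of type $\br$, and of forms
\[
\lambda^i_{j'}-\lambda^{i'}_j+l,\qquad j\neq j',\quad c(j)=c(j'),\quad l\in\IZ .
\]
Suppose a form of the last kind divided a reduced denominator. The numerator would not vanish identically on the corresponding hyperplane. By density this would remain true for some fixed integral $(b^i)$, and the block would have a pole along a Levi hyperplane.

For integral $(b^i)$, however, $\CF_\br/\ch\sM$ is $D/D_L$ times a trace of the operators $\gamma^{-1}\CV$ on the spaces $\Wh(M_{\lambda^i})$. By Lemma \ref{lem:top} it has no such pole. So only the resonances of type $\br$ remain.

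\emph{Residues.} At a generic point of such a resonance, the series $\CT^L(\bl-\bar\bnu)$ and the ratios of $\gamma$ are regular. Let $\mathsf R_B$ and $\mathsf R$ be the fractions in \eqref{eq:rec} for the types $(1,\ldots,1)$ and $\br$. By Proposition \ref{prop:T} and the uniqueness of the expansion \eqref{eq:expand}, the pole of $B_\bnu$ is simple. Its residue is $\mathsf R_B\,B_{\bnu'}(\widetilde{\bl})$, where $\bnu'$ is obtained by subtracting $d\beta$ from $\nu_i$. Since $\bl-\bar\bnu=\widetilde{\bl}-\bar\bnu'$, formula \eqref{eq:transform} gives the recursion with coefficient $\mathsf R_B\,\gamma(\widetilde{\bl})/\gamma(\bl)$.

It remains to identify this coefficient with $\mathsf R$. Only the coordinates $p$ and $p'$ differ between $\lambda=\lambda^i$ and $\tl$, and comparing factors gives
\[
\frac{\Pi^-(y)}{\Pi^-_B(y)}=\frac{g(y,\lambda)}{g(y,\tl)},\qquad
\frac{\Pi^+(y)}{\Pi^+_B(y)}=\frac{g(\lambda,y)}{g(\tl,y)} .
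\]
For instance, the first ratio adds the factors $(\lambda_p-y_j)_d$ with $j<p$ in the block of $p$, and removes those with $j<p'$ in the block of $p'$. It follows that $\Pi^0/\Pi^0_B=g(\tl,\tl)/g(\lambda,\lambda)$, and that
\[
\frac{\Pi^-(\lambda^{i-1})\,\Pi^+(\tl^{i+1})}{\Pi_B^-(\lambda^{i-1})\,\Pi_B^+(\tl^{i+1})}=\prod_{l=1}^n\frac{g(\lambda^{l-1},\lambda^l)}{g(\tl^{l-1},\tl^l)} .
\]
For $n=1$, the last equality uses the invariance of $g$ under a common shift of its arguments. Hence $\mathsf R/\mathsf R_B=\gamma(\widetilde{\bl})/\gamma(\bl)$.

\emph{Limit.} Proposition \ref{prop:T} gives $\CT_\infty=H/D$ and $\CT^L_\infty=1/D_L$. So $\sum B_\bnu x^\bnu$ tends to $HD_L/D$. For each pair $j<j'$ in a block, the total shift in the arguments of the Gamma functions is the same in the numerator and the denominator of $\gamma(\bl)$. Therefore $\gamma(\bl-\bar\bnu)/\gamma(\bl)\to1$, and \eqref{eq:transform} tends to $H$.
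\end{proof}

\section{Comparison of partition functions and conformal blocks}\label{sec:comp}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The substitution \eqref{eq:mirror} preserves each $z_i$ and each $Q_c$. It therefore preserves $H$ and $\ch\sM$. By \eqref{eq:char},
\[
K_\br\,\ch\sM=\prod_c\prod_{s\geq1}(1-Q_c\cdots Q_{c+s-1})^{-r_c}.
\]
Propositions \ref{prop:Zlim} and \ref{prop:F} now show that the two sides of \eqref{eq:main} have the same limit.

Put $\Xi(\bl)=\prod_{i,p}\eta_{i,c(p)}^{b^i_p}$, which does not depend on $\lambda^0$. Passing from $\bl$ to $\widetilde{\bl}$ subtracts $d(\varepsilon_p-\varepsilon_{p'})$ from $b^i$, adds it to $b^{i+1}$, and preserves all the masses $m^j$. Hence
\[
\frac{\Xi(\widetilde{\bl})}{\Xi(\bl)}=\Big(\frac{\eta_{i,c(p')}\,\eta_{i+1,c(p)}}{\eta_{i,c(p)}\,\eta_{i+1,c(p')}}\Big)^d
=\prod_{c=c(p)}^{c(p')-1}\Big(\frac{x_{i,c}}{q_{i,c}}\Big)^d .
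\]
Together with Proposition \ref{prop:F}, this shows that the right hand side of \eqref{eq:main} satisfies the recursion of type $\br$ in the variables $q$. So does the left hand side, by Proposition \ref{prop:Zrec}. The theorem follows from Lemma \ref{lem:unique}.
\end{proof}

For a linear quiver, let $\lambda^0,\ldots,\lambda^n\in\IC^N$ be arbitrary. Define $Z^{\rm lin}_\br$ by \eqref{eq:Z}, and $\eta_{i,c}$, $x_{i,c}$ by \eqref{eq:G} and \eqref{eq:mirror}, with $\mu^0=\mu^n=\emptyset$ in all the sums. This is the $U(N)^{n-1}$ theory with $N$ flavours at each end, whose masses are $\lambda^0$ and $\lambda^n$.

\begin{coro}\label{cor:linear}
For every $\br$, the partition function of the linear quiver is a sphere block with two full and $n$ simple punctures:
\[
Z^{\rm lin}_\br=\prod_{1\leq i<j\leq n}(1-z_{ij})^{Nm^i(m^j+1)/\kappa}\ \prod_{i,p}\eta_{i,c(p)}^{\,b^i_p}\ \
\big\langle\lambda^n\big|\,\sV_n\,x_{n-1}^{\deg}\,\sV_{n-1}\cdots x_1^{\deg}\,\sV_1\,\big|\lambda^0\big\rangle .
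\]
\end{coro}

\begin{proof}
Extend the sequence to a chain with $n+1$ nodes. In Theorem \ref{thm:main}, set all the couplings of the nodes $n$ and $n+1$ to zero. Then $K_\br=1$, the extra edge contributes $1$, and the trace reduces to the stated matrix element.
\end{proof}

For $n=2$ this is $U(N)$ theory with $2N$ flavours. Dropping the node index from the couplings, one finds
\[
\eta_{1,c}=1+q_c+q_cq_{c+1}+\cdots,\qquad\eta_{2,c}=1,\qquad x_c=1-\eta_{1,c}^{-1}.
\]
As a check, take $\br=(1,1)$, $q_0=q$ and $q_1=0$, and put $\lambda=\lambda^1$ and $e=1+\lambda_2-\lambda_1$. The corollary becomes
\[
{}_2F_1(-b^1_1,\,e+b^2_2;\,e;\,-q)=(1+q)^{b_1^1}\ {}_2F_1\Big(-b^1_1,\,-b^2_2;\,e;\,\frac q{1+q}\Big),
\]
which is Pfaff's transformation.

\appendix

\section{The rank one partition function}\label{app}

Let $Z_c(b^1,\ldots,b^n)$ be the series \eqref{eq:Z} for a one dimensional framing of color $c$, with arbitrary masses $b^i$.

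\begin{prop}\label{prop:rankone}
One has
\[
Z_c=\prod_{s\geq1}(1-Q_c\cdots Q_{c+s-1})^{-1}\ \prod_{i=1}^n\eta_{i,c}^{\,b^i}\ \prod_{i<j}(1-z_{ij})^{b^i(b^j+1)/\kappa}.
\]
\end{prop}

The proof uses a formal version of the saddle point method, written in multi-index notation.

\begin{lemm}\label{lem:saddle}
Let $\mathbb K$ be a field of characteristic zero and let $u$ be a finite set of variables. Let $\psi\in\mathbb K[[u]]$ have order at least two. There is $\phi\in\mathbb K[[t,\epsilon]]$, vanishing at $t=0$, such that for every $A\in\mathbb K[[u,\epsilon]]$
\[
\sum_{k\geq0}\frac{t^k}{k!\,\epsilon^{|k|}}\,A(\epsilon k,\epsilon)\,e^{\psi(\epsilon k)/\epsilon}\ \in\ e^{\phi/\epsilon}\,\mathbb K[[t,\epsilon]].
\]
\end{lemm}

\begin{proof}
Let $\partial_j=t_j\,\partial/\partial t_j$. Write the sum with $A=1$, and with $\psi$ replaced by $\tau\psi$, as $e^{\phi_\tau/\epsilon}$. Then $\phi_0=\sum t_j$ and
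\[
\frac{d\phi_\tau}{d\tau}=\psi(\epsilon\partial+\partial\phi_\tau)\cdot1 .
\]
By induction, every Taylor coefficient of $\phi_\tau$ in $\tau$ lies in $\mathbb K[[t,\epsilon]]$. The coefficient of each monomial in $t,\epsilon$ is polynomial in $\tau$, so one can take $\phi=\phi_1$. For general $A$ the sum equals $e^{\phi/\epsilon}A(\epsilon\partial+\partial\phi,\epsilon)\cdot1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rankone}]
Give $T_1$ and $T_2^\ell$ arbitrary weights $\epsilon_1,\epsilon_2$, so that the main text has $\epsilon_1=1$ and $\epsilon_2=-\kappa$. The coefficients of $Z_c$ are homogeneous of degree zero in $(b,\epsilon_1,\epsilon_2)$ and polynomial in $b$. Their poles lie on $\epsilon_1\epsilon_2=0$, because a subtorus acting nontrivially on both coordinate axes has compact fixed loci.

Let $Z^\circ$ be the series for $\ell=1$, with couplings $z_i$. The vertex operator formula of Carlsson and Okounkov \cite{CO} gives
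\begin{equation}\label{eq:CO}
Z^\circ=\prod_{s\geq1}\big(1-(z_1\cdots z_n)^s\big)^{-1}\prod_{i<j}(1-z_{ij})^{-b^i(b^j+\epsilon_1+\epsilon_2)/\epsilon_1\epsilon_2}.
\end{equation}

We will use the Euler--Maclaurin expansion. For $\omega\neq0$ and all integers $L$,
\begin{equation}\label{eq:EM}
\prod_{l=1}^L(\omega+l\epsilon)=\omega^L\,A_\omega(\epsilon L,\epsilon)\,e^{\psi_\omega(\epsilon L)/\epsilon},\qquad\psi_\omega(u)=\int_0^u\log(1+v/\omega)\,dv,
\end{equation}
where $A_\omega$ is an invertible power series. Shifting $L$ by a constant changes only $A_\omega$.

\emph{The pole at $\epsilon_1=0$.} To any fixed order in $q$ the number of rows is bounded. Put $k^i_s=\mu^i_s-\mu^i_{s+1}$. By \eqref{eq:E}, up to the mass, $\CE$ is a fixed integer combination of characters $T_2^{\ell j}(T_1^L-1)/(1-T_1^{-1})$, with $L$ linear in $k$. Its part of $T_2$-degree zero is
\begin{equation}\label{eq:degzero}
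\sum_{s\geq1}\ \sum_{\mu'_{s+1}<l\leq\mu'_s}T_1^{\mu_s+1-l},
\end{equation}
where $\mu,\mu'$ are its two arguments. In the denominator of \eqref{eq:Z} this part contributes $k!\,\epsilon_1^{|k|}$. All other factors have the form \eqref{eq:EM}, with $\omega=b^i+j\epsilon_2$, or with $\omega=j\epsilon_2$ and $j\neq0$. By Lemma \ref{lem:saddle}, $\log Z_c$ has at most a simple pole at $\epsilon_1=0$.

\emph{The pole at $\epsilon_2=0$.} Now bound the row lengths instead. Write the number of rows of length $s$ in $\mu^i$ as $\ell k^i_s+e^i_s$, with $0\leq e^i_s<\ell$. Before the color zero part is taken, \eqref{eq:E} is a fixed combination of characters $T_1^j(T_2^L-1)/(1-T_2^{-1})$, with $L$ linear in $\ell k+e$. The color zero part of such a character gives a product \eqref{eq:EM} with $\epsilon=\epsilon_2$ and upper limit $L(k)+\lfloor L(e)/\ell\rfloor$. The part of $T_1$-degree zero in the denominator contributes $k!\,\epsilon_2^{|k|}$. A group of $\ell$ equal rows of length $s$ contributes $z_i^s$ and does not change the colors of the other rows.

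Hence, for fixed $e$, the sum over $k$ is a monomial in $q$ times a sum as in Lemma \ref{lem:saddle}, with $t$ and $\psi$ independent of $e$. The term $e=0$ is exactly $Z^\circ$. It follows that $\log(Z_c/Z^\circ)$ is regular at $\epsilon_2=0$.

\emph{Conclusion.} By homogeneity, each coefficient of $\log(Z_c/Z^\circ)$ is a linear form in $(b,\epsilon_1,\epsilon_2)$ divided by $\epsilon_1$. Set $\epsilon_1=1$ and $\epsilon_2=-\kappa$. By \eqref{eq:CO},
\[
\log Z_c=\frac1\kappa\log\prod_{i<j}(1-z_{ij})^{b^i(b^j+1)}+\mathcal L,
\]
where $\mathcal L$ is an affine linear function of $(b,\kappa)$.

Now let $\kappa\to\infty$ in \eqref{eq:Z}. The leading behavior of the weights of nonzero $T_2$-degree is determined by \eqref{eq:E} at $T_1=1$, where it is a function of $\mu$ plus a function of $\mu'$. So these weights cancel between numerator and denominator. The remaining weights \eqref{eq:degzero} give the binomial coefficients in \eqref{eq:G}. Therefore $\mathcal L=\log G_c(b)$, and linearity gives $G_c(b)=G_c(0)\prod_i\eta_{i,c}^{b^i}$.

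Finally take $b=0$ in \eqref{eq:G}. If all the $\mu^i_{s+1}$ are equal, the binomial coefficients force $\mu^i_s\leq\mu^{i-1}_s$ for all $i$, so all the $\mu^i_s$ are equal too. By descending induction on $s$ the partitions $\mu^i$ coincide. Summing over their columns gives $G_c(0)=\prod_{s\geq1}(1-Q_c\cdots Q_{c+s-1})^{-1}$.
\end{proof}

\end{document}
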